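\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\def\mc{\mathcal}
\def\mb{\mathbb}
\def\Ind{\operatorname{Ind}}
\def\dist{\operatorname{dist}}
\def\diag{\operatorname{diag}}
\def\col{\operatorname{col}}
\def\bk{\boldsymbol{\kappa}}

\begin{document}

\title{Lifting normal elements modulo\\ an ideal of stable rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the lifting theorem of Brown, Douglas and Fillmore with the compact operators replaced by an arbitrary ideal $I$ of stable rank one. If $a$ is normal modulo $I$ and has trivial index, then there is a normal $b$ with $a-b\in I$ and $\|a-b\|\le C\|a^*a-aa^*\|^{1/2}$, where $C$ is universal. In particular, normal elements lift from every quotient of a $C^*$-algebra of stable rank one. For the proof we extend the Kachkovskiy--Safarov estimate for the distance to the normal elements from real rank zero to all unital $C^*$-algebras. We then determine the plane sets in which the spectrum of a lifting can always be kept, and we show that the pointwise Fredholm index is the only obstruction to lifting a normal element from the corona algebra of $C_0(X)\otimes K$ when $\dim X\le1$.
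\end{abstract}

\section{Introduction}\label{Intro}

The aim of this paper is to lift normal elements modulo an ideal of stable rank one which need not be simple and need not contain any projections. The problem goes back to Brown, Douglas and Fillmore. Given a closed ideal $I$ in a unital $C^*$-algebra $A$, when is a normal element $x\in A/I$ the image of a normal element of $A$? If $A=B(H)$ and $I$ is the ideal $K$ of compact operators, they proved that this happens exactly when the Fredholm indices of the translates of $x$ vanish \cite{bdf}. For ideals of stable rank one, Nagy showed that a unitary of index zero lifts to a unitary \cite{na}. On the other hand, Brown and Lee \cite{bl} studied $I=C_0(X)\otimes K$ for an interval or a circle $X$, and found that $K$-theory does not decide whether a projection lifts to a projection. One might therefore expect non-stable obstructions to finding normal liftings as well.

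Let us say that $x$ has \emph{trivial index} if every $x-\lambda$, $\lambda\in\mb C$, is a limit of images of invertible elements of $A$. When $I$ has stable rank one, this means that $x-\lambda$ is a limit of invertible elements whose index in $K_0(I)$ is zero. For normal elements of the Calkin algebra it is the condition of \cite{bdf}. Our main result, Theorem \ref{T:main}, is the following. \emph{If $I$ has stable rank one, and the image of $a\in A$ is normal and has trivial index, then there is a normal $b\in A$ such that}
\begin{equation}\label{E:main}
a-b\in I\qquad\text{and}\qquad\|a-b\|\le C\,\|a^*a-aa^*\|^{1/2}.
\end{equation}
The constant $C$ is universal, and by homogeneity no other exponent is possible. The theorem also holds for ideals with the weaker property IR of Friis and R{\o}rdam. If $A$ itself has stable rank one, the index condition is automatic. Thus \emph{every normal element in a quotient of a $C^*$-algebra of stable rank one lifts to a normal element.} As far as we know, these statements are new even without the estimate.

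For $I=K$, a quantitative theorem is due to Berg and Davidson \cite{bd}, and \eqref{E:main} is due to Kachkovskiy and Safarov \cite{ks}. When $I$ has a quasicentral approximate identity of projections, one can cut $a$ into blocks and use Lin's theorem on almost commuting matrices \cite{lin} or its generalization in \cite{fr1}; see \cite{elp,fr2} for this method. Essentially normal multipliers of certain simple algebras of real rank zero were treated by Lin \cite{lin2}. There are also classification theorems for extensions by simple ideals with purely infinite corona algebras \cite{gln,nw}. None of this applies to a general ideal of stable rank one. Already $C_0(\mb R)\otimes K$ is neither simple nor has a non-zero projection.

Our proof has two parts. The first is the inequality
\begin{equation}\label{E:dist}
\dist(a,\text{normal elements})\le C_0\max\Big\{\|[a,a^*]\|^{1/2},\ \sup_{\lambda\in\mb C}\dist(a-\lambda,GL(A))\Big\}
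\end{equation}
in \emph{every} unital $C^*$-algebra. Kachkovskiy and Safarov \cite{ks} proved it for algebras of real rank zero, with $GL(A)$ replaced by its identity component and with approximants of finite spectrum. The second part applies \eqref{E:dist}, not in $A$, but in an algebra of elements which commute with $a$ modulo $I$. We have no control over the real rank of this algebra, so the generality of \eqref{E:dist} is needed. The resulting normal element can be moved back into $a+I$ at the cost of an arbitrarily small self-commutator, and the process is then repeated. Interpolation along quasicentral approximate identities is a familiar way to lift homotopies approximately (see \cite{sh}), and a similar alternation of approximation and return to the coset is used for quasinilpotent elements in \cite{lg}.

The sections are organized as follows. In Section \ref{Index} we discuss the index condition and prove a perturbation lemma. In Section \ref{Lifting} we prove the main theorem, assuming \eqref{E:dist}. In Section \ref{Splitting} we show that the spectrum of a lifting can be kept inside any locally connected plane continuum. We also give necessary and sufficient conditions for $I=C_0(X)\otimes K$ with $\dim X\le1$, and we end with two examples. The second shows that trivial index is not a necessary condition for every ideal of stable rank one. Section \ref{Appendix} contains the proof of \eqref{E:dist}.

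\section{Trivial index}\label{Index}

Unless stated otherwise, $A$ is a unital $C^*$-algebra, $I$ is a closed two-sided ideal, and $\pi:A\to A/I$ is the quotient map. The case $I=A$ is allowed. For invertible $y\in A/I$ we write $\Ind(y)$ for the image of its $K_1$-class under the index map $K_1(A/I)\to K_0(I)$.

\begin{defn}
An element $x\in A/I$ has \textbf{trivial index} if $x-\lambda$ belongs to the closure of $\pi(GL(A))$ for every $\lambda\in\mb C$. For $a\in A$ we put
\[
d_A(a)=\sup_{\lambda\in\mb C}\dist(a-\lambda,GL(A)).
\]
\end{defn}

\begin{defn}(Friis and R{\o}rdam \cite{fr1})
Let $R(A)$ be the set of $c\in A$ whose image in each quotient of $A$ is invertible as soon as it is left or right invertible. We say that $A$ has \textbf{IR} if $R(A)\subset\overline{GL(A)}$. A non-unital algebra has IR if its unitization does.
\end{defn}

Membership in $R(A)$ can be tested in irreducible representations, because a non-invertible positive element is non-invertible in some irreducible representation. Algebras of stable rank one have IR trivially. Purely infinite simple algebras also have IR (see \cite{fr1} and \cite[Proposition 4.1]{br}).

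\begin{prop}\label{P:index}
Suppose that $I$ has stable rank one and $x\in A/I$ is normal.
\begin{itemize}
\item[(1)] $x$ has trivial index if and only if each $x-\lambda$ is a limit of invertible elements $y$ with $\Ind(y)=0$.
\item[(2)] If $\sigma(x)$ is nowhere dense, or if $A/I$ is purely infinite and simple, then $x$ has trivial index if and only if $\Ind(x-\lambda)=0$ for all $\lambda\notin\sigma(x)$.
\end{itemize}
\end{prop}

\begin{proof}
By \cite{na}, a unitary of index zero in $A/I$ lifts to a unitary. Positive invertible elements always lift to invertible elements. Hence $\pi(GL(A))$ is the set of invertible elements of index zero, which gives (1).

In (2), necessity follows from the continuity of the index, and sufficiency is clear when $\sigma(x)$ is nowhere dense. Let $B=A/I$ be purely infinite and simple, let $\lambda\in\sigma(x)$ and $\epsilon>0$, and put $y=x-\lambda$. The hereditary subalgebra generated by $(\epsilon-|y|)_+$ contains non-zero orthogonal projections $p_1,p_2$. With $p=p_1+p_2$, the element $y'=(1-p)y(1-p)$ is within $2\epsilon$ of $y$. It is neither left nor right invertible in the purely infinite simple algebra $(1-p_1)B(1-p_1)$. By IR it is within $\epsilon$ of an invertible element $g$ of that corner. Every class in $K_1(B)$ is represented by a unitary $u$ of $p_1Bp_1$ \cite{cu}, so we can make the $K_1$-class of $g+\epsilon u$ zero. This element is within $4\epsilon$ of $y$.
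\end{proof}

In the proof of the main theorem, the hypothesis on $I$ enters only through the next lemma.

\begin{lem}\label{L:invertible}
Suppose that $I$ has IR. Let $\delta>0$, and let $c\in A$ satisfy $\pi(c)\in\pi(GL(A))$ and $\|[c,c^*]\|\le\delta^2$. Then there is an invertible $c'\in c+I$ with $\|c-c'\|\le5\delta$.
\end{lem}

\begin{proof}
Choose $g\in GL(A)$ with $g^{-1}c\in1+I$, and let $\tilde I=I+\mb C1$. An element of $1+I$ which is a limit of invertible elements of $\tilde I$ is, after rescaling them, a limit of invertible elements in $1+I$. If $I$ has stable rank one, this finishes the proof.

In general it suffices to find $c_1\in(c+I)\cap R(A)$ with $\|c-c_1\|\le4\delta$. Indeed, an irreducible representation of $\tilde I$ either kills $I$ or extends to $A$ on the same Hilbert space, so that $g^{-1}c_1\in R(\tilde I)$.

Let $S$ be the set of $\rho\in\hat A$ for which $\rho(c)$ is not right invertible. For small $\eta>0$ the element $k=(\eta-cc^*)_+$ lies in $I$, and $S=\{\rho:\|\rho(k)\|\ge\eta\}$. Thus $S$ is compact, and none of its members kills $I$. Let $f$ be a continuous function of $|c|$, with values in $[0,1]$, which is $1$ on $[0,\delta]$ and $0$ on $[2\delta,\infty)$. Since $c^*c\le cc^*+\delta^2$, we have $\|\rho(f)\|=1$ for $\rho\in S$. As $e$ runs through an increasing approximate identity of $I$, the open sets $\{\rho:\|\rho(fef)\|>1/2\}$ increase and cover $S$. Fix an $e$ whose set contains $S$, and put $h=\min(2fef,1)$. Then $h$ is a positive contraction in $I$, $\|ch\|\le2\delta$, and $\rho(1-h)$ is not invertible if $\rho(c)$ is not right invertible.

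By symmetry there is a positive contraction $h'\in I$ such that $\|h'c\|\le2\delta$, and $\rho(1-h')$ is not invertible if $\rho(c)$ is not left invertible. Put $c_1=(1-h')c(1-h)$, so that $\|c-c_1\|\le4\delta$. Suppose that $\rho(c_1)$ is left invertible. Then the self-adjoint operator $\rho(1-h)$ is invertible. Hence $\rho(c)$ is right invertible and $\rho((1-h')c)$ is left invertible. It follows in turn that $\rho(c)$, $\rho(1-h')$ and $\rho(c_1)$ are invertible. The case of a right inverse is symmetric.
\end{proof}

\section{Lifting normal elements}\label{Lifting}

We now state \eqref{E:dist} in the form in which it will be used. Its proof is independent of the rest of the paper and is postponed to Section \ref{Appendix}.

\begin{thm}\label{T:distance}
There is a constant $C_0$ with the following property. If $A$ is any unital $C^*$-algebra, $\delta>0$, and $a\in A$ satisfies $\|[a,a^*]\|\le\delta^2$ and $d_A(a)\le\delta$, then there is a normal $b\in A$ with nowhere dense spectrum such that $\|a-b\|\le C_0\delta$.
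\end{thm}

The element $b$ need not lie in $a+I$. The next lemma restores this condition and loses arbitrarily little normality.

\begin{lem}\label{L:improve}
Suppose that $I$ has IR, that $x=\pi(a)$ is normal with trivial index, and that $\|[a,a^*]\|^{1/2}<\delta$. For every $\eta>0$ there is $a'\in a+I$ such that
\[
\|a-a'\|\le6C_0\delta\qquad\text{and}\qquad\|[a',a'^*]\|<\eta.
\]
\end{lem}

\begin{proof}
Write $B_\infty=\ell^\infty(B)/c_0(B)$, and identify $B$ with the constant sequences. Let $\pi_\infty:A_\infty\to(A/I)_\infty$ be the induced map, and put
\[
D=\{y\in A_\infty\mid\pi_\infty(y)\text{ commutes with $x$ and $x^*$}\}.
\]
This is a unital $C^*$-algebra, and it contains $a$ because $x$ is normal.

We claim that $d_D(a)\le5\delta$. Fix $\lambda$. Since $x$ has trivial index, there are $c_n\to a-\lambda$ with $\pi(c_n)\in\pi(GL(A))$, and we may assume that $\|[c_n,c_n^*]\|\le\delta^2$. Lemma \ref{L:invertible} gives invertible $c_n'\in c_n+I$ within $5\delta$ of $c_n$. Let $c'$ and $w$ be the classes in $A_\infty$ of $(c_n')$ and $(c_n'|c_n'|^{-1})$. Then $w$ is unitary, and
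\[
c'=w|c'|,\qquad\pi_\infty(c')=x-\lambda,\qquad\|c'-(a-\lambda)\|\le5\delta.
\]
The unitary $u=\pi_\infty(w)$ satisfies $x-\lambda=u|x-\lambda|$. By normality, $u|x-\lambda|^2u^*=|x-\lambda|^2$. Hence $u$ commutes with $|x-\lambda|$, and therefore with $x$ and $x^*$. So $w$ and $c'$ belong to $D$, and $c'$ is the limit of the invertible elements $w(|c'|+\epsilon)$ of $D$. This proves the claim.

By Theorem \ref{T:distance} there is a normal element of $D$ within $5C_0\delta$ of $a$. A sufficiently late term $c$ of a sequence representing it satisfies
\[
\|a-c\|\le6C_0\delta,\qquad\|[c,c^*]\|<\eta/8,\qquad\|\pi([c,a^*])\|<\eta/8.
\]
Put $k=a-c$. Since $\pi([a,a^*])=0$, we have $\|\pi([c,k^*])\|<2\eta/8$ and $\|\pi([k,k^*])\|<3\eta/8$. Let $e$ run through an approximate identity of $I$ which is quasicentral in $A$, and set
\[
a_e=a-ek=c+(1-e)k.
\]
Then $a_e\in a+I$ and $\|a-a_e\|\le6C_0\delta$. Up to an error which tends to zero, $[a_e,a_e^*]$ equals
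\[
[c,c^*]+(1-e)\big([c,k^*]+[c,k^*]^*\big)+(1-e)^2[k,k^*].
\]
As $\|(1-e)y\|\to\|\pi(y)\|$ for every $y\in A$, we get $\limsup_e\|[a_e,a_e^*]\|<(1+4+3)\eta/8=\eta$.
\end{proof}

\begin{thm}\label{T:main}
There is a constant $C$ with the following property. Let $I$ be an ideal of stable rank one, or more generally an ideal with IR, in a unital $C^*$-algebra $A$. If $a\in A$, and $\pi(a)$ is normal with trivial index, then there is a normal $b\in A$ such that
\[
a-b\in I\qquad\text{and}\qquad\|a-b\|\le C\|[a,a^*]\|^{1/2}.
\]
\end{thm}

\begin{proof}
We may assume that $\delta=2\|[a,a^*]\|^{1/2}$ is positive. The index condition depends only on the coset $a+I$, so Lemma \ref{L:improve} can be applied repeatedly. Starting from $a_0=a$, we obtain $a_n\in a+I$ with
\[
\|[a_n,a_n^*]\|^{1/2}<2^{-n}\delta,\qquad\|a_n-a_{n+1}\|\le6C_02^{-n}\delta.
\]
The limit $b$ is normal and lies in $a+I$, and $\|a-b\|\le12C_0\delta$. Take $C=24C_0$.
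\end{proof}

\begin{cor}\label{C:srone}
Let $A$ be a $C^*$-algebra of stable rank one, not necessarily unital.
\begin{itemize}
\item[(1)] Every normal element in a quotient of $A$ lifts to a normal element of the same norm.
\item[(2)] For self-adjoint $h,k\in A$ there are commuting self-adjoint $h',k'\in A$ such that $h-h'$ and $k-k'$ lie in the closed ideal generated by $[h,k]$ and have norm at most $\sqrt2\,C\|[h,k]\|^{1/2}$.
\end{itemize}
\end{cor}

\begin{proof}
Adjoin a unit if necessary. Ideals of $A$ have stable rank one \cite{ri}, and every element of a quotient has trivial index. So Theorem \ref{T:main} gives a normal lifting, which lies in the original algebra. To correct its norm, apply the radial retraction onto a disc. For (2), apply the theorem to $h+ik$ and the ideal generated by $[h,k]$.
\end{proof}

In the following situation the classical statement carries over word for word.

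\begin{cor}\label{C:bdf}
Suppose that $I$ has stable rank one, that $x\in A/I$ is normal, and that either $\sigma(x)$ is nowhere dense or $A/I$ is purely infinite and simple. If $\Ind(x-\lambda)=0$ for all $\lambda\notin\sigma(x)$, then $x$ lifts to a normal element. The converse holds if the densely defined lower semicontinuous traces on $I$ separate $K_0(I)$.
\end{cor}

\begin{proof}
The first assertion follows from Proposition \ref{P:index} and Theorem \ref{T:main}. Conversely, let $b$ be a normal lifting and let $0<r<\dist(\lambda,\sigma(x))$. The normal contraction $(b-\lambda)\max(|b-\lambda|,r)^{-1}$ lifts the unitary part of $x-\lambda$. It defines a homomorphism $C(\overline{\mb D})\to A$ which maps $C_0(\mb D)$ into $I$, where $\mb D$ is the open unit disc. By naturality, $\Ind(x-\lambda)$ comes from $K_0(C_0(\mb D))$. Each trace pulls back to a Radon measure on $\mb D$, and such a measure vanishes on this group.
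\end{proof}

\section{Splitting of extensions}\label{Splitting}

Let $\Omega\subset\mb C$ be a non-empty compact set. A unital homomorphism $C(\Omega)\to A/I$ is the same as a normal element with spectrum in $\Omega$. So the corresponding extension splits unitally exactly when this element has a normal lifting with spectrum in $\Omega$. We first consider connected sets.

\begin{thm}\label{T:peano}
Let $\Omega$ be connected and locally connected, and suppose that $I$ has IR. Every normal $x\in A/I$ with trivial index and with spectrum in $\Omega$ lifts to a normal element with spectrum in $\Omega$.
\end{thm}

\begin{proof}
We may assume that $\Omega$ is not a point. Let $U_0,U_1,\dots$ be the components of its complement in the Riemann sphere, with $\infty\in U_0$. We use the classical facts that each $U_k$ is simply connected with locally connected boundary, that the diameters tend to zero if there are infinitely many components \cite[Chapter VI]{wh}, and that a Riemann map $\psi_k:\mb D\to U_k$ extends continuously to $\overline{\mb D}$ \cite[Theorem 2.1]{po}. Put $\lambda_k=\psi_k(0)$, arranging that $\lambda_0=\infty$. Define $\varrho:\mb C\setminus\{\lambda_1,\lambda_2,\dots\}\to\Omega$ to be the identity on $\Omega$, and elsewhere by $\varrho(\psi_k(z))=\psi_k(z/|z|)$. The facts just quoted show that $\varrho$ is continuous. Hence it suffices to find a normal lifting whose spectrum contains no $\lambda_k$, and then to apply $\varrho$.

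Let $b$ be a normal lifting given by Theorem \ref{T:main}. Applying Lemma \ref{L:invertible} to elements which converge to $b-\lambda_k$, we see that $b-\lambda_k\in\overline{GL(A)}$. For $k\ge1$ choose a closed disc in $U_k$ with centre $\lambda_k$ and radius $r_k\le2^{-k}$, and let $E_k\in A^{**}$ be its spectral projection for $b$. By \cite[Theorem 2.2]{ro} there is a unitary $w_k\in A$ which agrees on $1-E_k$ with the polar part of $b-\lambda_k$. Since $b$ is normal, $w_k$ commutes with $E_k$. The element
\[
y_k=\lambda_k+w_k\max(|b-\lambda_k|,r_k)-b
\]
satisfies $y_k=E_ky_kE_k$ and $\|y_k\|\le2r_k$. It lies in $I$, because $y_k=y_kg(b)$ for some $g\in C_0(U_k)$. Now $b+\sum y_k$ equals $\lambda_k+r_kw_k$ on $E_k$ and equals $b$ on $1-\sum E_k$. It is a normal lifting whose spectrum misses the interiors of the discs.
\end{proof}

\begin{cor}
The following conditions on $\Omega$ are equivalent.
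\begin{itemize}
\item[(i)] Every unital homomorphism from $C(\Omega)$ into a quotient of a unital $C^*$-algebra of stable rank one has a unital lifting.
\item[(ii)] $\Omega$ is connected and locally connected.
\end{itemize}
\end{cor}

\begin{proof}
Theorem \ref{T:peano} shows that (ii) implies (i). Conversely, take a continuous map of the Cantor set onto $\Omega$. By (i) for $C[0,1]$ it extends to a map of $[0,1]$ onto $\Omega$, and (ii) follows.
\end{proof}

We turn to the algebras studied in \cite{bl}. Let $X$ be any locally compact separable metric space with $\dim X\le1$, and let $I=C_0(X)\otimes K$, where $K$ acts on the separable Hilbert space $H$. Then $I$ has stable rank one \cite{ri}, and $M(I)$ consists of the bounded $*$-strongly continuous functions from $X$ to $B(H)$. We take $A=M(I)$. Here the index condition can be checked at each point separately.

\begin{lem}\label{L:selection}
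Let $S\in M(I)$ and $\epsilon>0$. Suppose that each $S(t)$ is essentially normal, and has index zero if it is Fredholm. Let $S(t)=v_t|S(t)|$ be the polar decomposition, and let $E_t$ be the spectral subspace of $|S(t)|$ for $[0,\epsilon)$. Then there is a unitary $w\in M(I)$ with $w(t)=v_t$ on $E_t^\perp$ for all $t$. In particular, $\|S-w|S|\,\|\le2\epsilon$.
\end{lem}

\begin{proof}
Let $F_t$ be the spectral subspace of $|S(t)^*|$ for $[0,\epsilon)$. Then $\dim E_t=\dim F_t$. In the Fredholm case this follows from the index condition, and otherwise both dimensions are infinite by essential normality. Since $v_t$ maps $E_t^\perp$ isometrically onto $F_t^\perp$, the set $\mc U_t$ of unitaries which agree with $v_t$ on $E_t^\perp$ is non-empty. It is closed for the complete metric
\[
d(w,w')=\sum_i2^{-i}\big(\|(w-w')\xi_i\|+\|(w-w')^*\xi_i\|\big)
\]
on the unitary group, where $(\xi_i)$ is an orthonormal basis. Since $\dim X\le1$, Michael's theorem \cite[Theorem 1.2]{mi} gives a continuous selection $w(t)\in\mc U_t$, provided that the $\mc U_t$ are path connected, are equi-locally path connected, and depend lower semicontinuously on $t$.

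Two elements $w_0,w_1\in\mc U_t$ are joined in $\mc U_t$ by the path $w_s=w_0(w_0^*w_1)^s$, defined with the argument in $(-\pi,\pi]$. As $|z^s-1|\le|z-1|$ on the circle, we have $d(w_0,w_s)\le d(w_0,w_1)$. This gives the first two conditions.

For the third, fix $t_0$ and $w\in\mc U_{t_0}$. The sets $\{w':\varphi(w')>m-\eta\}$, where $\varphi(y)=\operatorname{Re}\sum_{i=1}^m\langle y\xi_i,w\xi_i\rangle$ and $\eta>0$, form a neighbourhood base at $w$. Let $g:[0,\infty)\to[0,1]$ be continuous, equal to $1$ near $0$ and to $0$ on $[\epsilon,\infty)$. The function
\[
Q(t)=v_t(1-g^2)(|S(t)|)+g(|S(t)^*|)\,w\,g(|S(t)|)
\]
belongs to $M(I)$. Each $Q(t)$ is a contraction, being the product of a co-isometric row, $\diag(v_t,w)$ and an isometric column. It agrees with $v_t$ on $E_t^\perp$ and maps $E_t$ into $F_t$. By the Russo--Dye theorem it lies in the closed convex hull of $\mc U_t$. As $g$ increases to the characteristic function of $[0,\epsilon)$, $Q(t_0)$ converges strongly to $w$. So for a suitable $g$ we have $\varphi(Q(t))>m-\eta$ for all $t$ near $t_0$. For these $t$, some member of $\mc U_t$ satisfies the same inequality.
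\end{proof}

\begin{thm}\label{T:families}
Let $I=C_0(X)\otimes K$ with $\dim X\le1$, and let $T\in M(I)$ satisfy $[T,T^*]\in I$. The following are equivalent.
\begin{itemize}
\item[(i)] $\pi(T)$ lifts to a normal element of $M(I)$.
\item[(ii)] For all $t\in X$ and $\lambda\in\mb C$, the operator $T(t)-\lambda$ has index zero if it is Fredholm.
\item[(iii)] $\pi(T)$ has trivial index.
\end{itemize}
In this case there is a normal lifting within $C\|[T,T^*]\|^{1/2}$ of $T$.
\end{thm}

\begin{proof}
Normal Fredholm operators have index zero, so (i) implies (ii). If (ii) holds, Lemma \ref{L:selection} shows that $T-\lambda$ is within $3\epsilon$ of the invertible element $w(|T-\lambda|+\epsilon)$, which gives (iii). The rest is Theorem \ref{T:main}.
\end{proof}

\begin{cor}\label{C:split}
Let $I$ and $T$ be as in Theorem \ref{T:families}. Suppose that the spectrum of $\pi(T)$ lies in a locally connected compact set $\Omega$ with components $\Omega_1,\dots,\Omega_m$, and let $p_1,\dots,p_m$ be the corresponding spectral projections. Then $\pi(T)$ has a normal lifting with spectrum in $\Omega$ if and only if condition (ii) holds and the $p_j$ lift to projections in $M(I)$ with sum $1$.
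\end{cor}

\begin{proof}
Necessity is clear. Conversely, let $P_j$ be such liftings. We may replace $T$ by $\sum T_j$, where $T_j=P_jTP_j$. Fix $t$, and let $n_j(\lambda)$ be the index of $T_j(t)-\lambda$ on $P_j(t)H$, whenever it is defined. The function $n_j$ is defined and locally constant off $\Omega_j$. Off $\Omega$ it equals $-\sum_{i\ne j}n_i$, which is defined and locally constant near $\Omega_j$. The two functions patch to a locally constant function on $\mb C$ which vanishes near infinity. Hence each $n_j$ is zero off $\Omega_j$. By (ii) it is then zero wherever it is defined.

Apply Lemma \ref{L:selection} to $S=T_j-\lambda P_j+(1-P_j)$ with $\epsilon<1$. The resulting unitary is the identity on $1-P_j$. So $T_j-\lambda P_j$ is a limit of invertible elements of $P_jM(I)P_j$. The ideal $P_jIP_j$ of this corner is hereditary in $I$ and so has stable rank one. Now apply Theorem \ref{T:peano} in each corner, and add the results.
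\end{proof}

If $m=2$ and $X$ is an interval or a circle, the condition on the projections is decided by the essential codimensions of \cite[Section 3]{bl}. That criterion and the Fredholm index therefore form a complete set of obstructions to splitting. We finish with two examples which mark the limits of our results.

\begin{ex}
Connectedness is needed in Theorem \ref{T:peano}, as the non-liftable projections of \cite{bl} show. For a simple instance take $X=\mb R$ and $T(t)=f(t)p$, where $p$ is a projection of rank one and the continuous function $f$ increases from $0$ to $1$. Then $\pi(T)$ is a projection with trivial index. A projection lifting it would be a norm continuous path of projections with limits $0$ and $p$, which is impossible.
\end{ex}

\begin{ex}
The converse in Corollary \ref{C:bdf} fails without a hypothesis on $K_0(I)$. There is an embedding of $C(\mb T^2)$ into an AF algebra which is injective on $K_0$ \cite{el}. Restrict it to $C_0(\mb D)$ for a disc in $\mb T^2$, and let $I$ be the hereditary subalgebra generated by the image. Then $I$ is AF, and the map extends to a homomorphism $C(\overline{\mb D})\to M(I)$. The image $b$ of the coordinate function is normal. However, $\pi(b)$ is a unitary whose index is the image of a generator of $K_0(C_0(\mb D))$, and this is not zero.
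\end{ex}

\section{Appendix}\label{Appendix}

Here we prove Theorem \ref{T:distance}. After rescaling, it asks for an approximation within a fixed distance, with no bound on $\|a\|$. We dilate $a$ approximately to a normal element, as in \cite{da,ks}, and push the spectrum onto a grid, as in \cite{fr1}. In \cite{ks} the grid is then cut by means of real rank zero. We leave it intact and prove instead a form of Loring's stability theorem for finite graphs \cite{lo} which is uniform in the size of the grid.

We work with sequences. Except in Lemmas \ref{L:orthogonal} and \ref{L:conjugate}, the unital algebra $A$ and all elements and maps depend on an index $n$, which is usually suppressed. We write $x\approx y$ if $\|x-y\|\to0$, we discard finitely many $n$ freely, and we represent $A$ faithfully on a Hilbert space $H$. Subscripts $1$ and $2$ on $a$, $b$, $Z$ and the coordinate $z$ denote real and imaginary parts. The letter $L$ stands for absolute constants.

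Two inequalities will be used. A finite column of operators satisfies
\begin{equation}\label{E:signs}
\|\col(y_i)\|\le\max_{\theta_i=\pm1}\Big\|\sum\theta_iy_i\Big\|,
\end{equation}
since $\sum y_i^*y_i$ is the average of $(\sum\theta_iy_i)^*(\sum\theta_iy_i)$. Also, if $Z$ is normal, $y$ is self-adjoint, and $f$ has bounded continuous derivatives up to order two on the plane, then
\begin{equation}\label{E:lipschitz}
\|[f(Z),y]\|\le L\|f\|_{C^2}\|[Z,y]\|;
\end{equation}
see \cite{apps} and \cite[Section 2]{ks}.

\begin{defn}
Let $\Sigma\subset\mb C$ be closed. A sequence of functions on $\Sigma$ is \textbf{uniform} if it is uniformly bounded and uniformly equicontinuous. The values may be finite rectangular matrices, with the operator norm, whose size depends on $n$. An \textbf{almost representation} of $\Sigma$ is a sequence of unital completely positive maps $\Phi:C(\Sigma_n)\to A$, with $\Sigma_n\subset\Sigma$ compact, such that $\Phi(fg)\approx\Phi(f)\Phi(g)$ for all scalar uniform $f,g$.
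\end{defn}

We apply $\Phi$ to a function on $\Sigma$ by restricting it, and to a matrix entry by entry. A relation which holds for all uniform sequences holds uniformly over any bounded, uniformly equicontinuous family, as one sees by choosing a worst member for each $n$.

\begin{lem}\label{L:matrix}
An almost representation satisfies $\Phi(FG)\approx\Phi(F)\Phi(G)$ for all matrix valued uniform $F,G$ of compatible sizes.
\end{lem}

\begin{proof}
Let $\Phi=W^*\rho(\cdot)W$ be a Stinespring dilation and $P=WW^*$. For scalar uniform $f$,
\[
\|(1-P)\rho(f)W\|^2=\|\Phi(\bar ff)-\Phi(\bar f)\Phi(f)\|\to0.
\]
The same holds for $\bar f$, so $\rho(f)P\approx P\rho(f)$. It suffices to prove this relation for matrices, with $P$ acting diagonally.

Fix $r>0$. Take lattice translates $\xi_i\ge0$ of one Lipschitz function, with supports of diameter at most $r$ and $\sum\xi_i^2=1$. Keep those whose supports meet $\Sigma_n$, say at $\mu_i$, and put $\xi=\col(\xi_i)$. The functions $\sum\theta_i\xi_i$ are uniform, so \eqref{E:signs} gives $\rho(\xi)P\approx P\rho(\xi)$. Constant matrices commute with $P$. Hence the relation holds for
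\[
\sum F(\mu_i)\xi_i^2=(\xi\otimes1)^*\diag(F(\mu_i))(\xi\otimes1).
\]
As $r\to0$, this function approximates $F$ on $\Sigma_n$ uniformly in $n$.
\end{proof}

We shall use this lemma without comment. By polynomial approximation it also gives $h(\Phi(F))\approx\Phi(h(F))$ for self-adjoint uniform $F$ and continuous $h$. Write $\hat y=\left(\begin{smallmatrix}0&y\\y^*&0\end{smallmatrix}\right)$.

\begin{lem}\label{L:plane}
Suppose that $\|[a,a^*]\|\le\delta^2$, where $0<\delta=\delta_n\to0$. There is an almost representation $\Phi$ of $\mb C$ with the following properties.
\begin{itemize}
\item[(1)] $\Phi(e^{isz_j})\approx e^{isa_j}$ for $j=1,2$, uniformly for $|s|\le1$.
\item[(2)] If $G_\lambda\approx a-\lambda$ uniformly in $\lambda$, and $h\in C_0(\mb R)$, then $h(\hat G_\lambda)\approx\Phi(h(\widehat{z-\lambda}))$ uniformly in $\lambda$.
\end{itemize}
\end{lem}

\begin{proof}
Fix a smooth $\chi\ge0$ supported in $[-1,1]$ with $\sum_{m\in\mb Z}\chi(t-m)^2=1$. Put
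\[
W=\col\big(\chi(a_1/\delta-m)\big),\qquad Z=\diag(m\delta+ia_2),
\]
keeping the finitely many $m$ for which the entry of $W$ is non-zero. Then $W$ is an isometry, $Z$ is normal, and $\|Z_1W-Wa_1\|\le\delta$. By \eqref{E:signs} and \eqref{E:lipschitz},
\[
\|Z_2W-Wa_2\|\le\max_\theta\Big\|\Big[a_2,\sum\theta_m\chi(a_1/\delta-m)\Big]\Big\|\le L\|[a_2,a_1/\delta]\|\le L\delta.
\]
It follows that $[Z,WW^*]\approx0$. By \eqref{E:lipschitz} and convolution with a smooth bump function, $[f(Z),WW^*]\approx0$ for every scalar uniform $f$. Thus $\Phi(f)=W^*f(Z)W$ is an almost representation.

Property (1) follows from $\|e^{isZ_j}W-We^{isa_j}\|\le|s|\,\|Z_jW-Wa_j\|$. For (2), we have $\widehat{Z-\lambda}\,(W\oplus W)\approx(W\oplus W)\hat G_\lambda$ uniformly in $\lambda$. This relation passes to the resolvents at $\pm i$, and then to all of $C_0(\mb R)$ by the Stone--Weierstrass theorem.
\end{proof}

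Let $\Gamma=\{z\in\mb C\mid z_1\in\mb Z\text{ or }z_2\in\mb Z\}$.

\begin{lem}\label{L:holes}
Suppose in addition that $d_A(a)\le\delta$. Then there is an almost representation $\Psi$ of $\Gamma$ such that $\|\Psi(e^{isz_j})-e^{isa_j}\|\le|s|+o(1)$ for $j=1,2$, uniformly for $|s|\le1$.
\end{lem}

\begin{proof}
Take $\Phi$ from Lemma \ref{L:plane}. Let $\lambda$ run through the centres of the closed unit squares of the grid. In matrices we keep only the squares which meet $\Sigma_n$, and we let $\Gamma_n$ be the union of their boundaries. Choose an invertible $G_\lambda=w_\lambda|G_\lambda|$ within $2\delta$ of $a-\lambda$. All relations below are uniform in $\lambda$.

For $h\in C_0[0,\infty)$ write $h_\lambda(z)=h(|z-\lambda|)$, and let $\zeta_\lambda(z)=(z-\lambda)/|z-\lambda|$. Lemma \ref{L:plane}(2), applied to the even extension of $h$, gives $h(|G_\lambda|)\approx h(|G_\lambda^*|)\approx\Phi(h_\lambda)$. Hence $[w_\lambda,\Phi(h_\lambda)]\approx0$. If $h(0)=0$, the odd extension gives $w_\lambda\Phi(h_\lambda)\approx\Phi(\zeta_\lambda h_\lambda)$. For $h\ge0$ with $h(0)=0$, we apply this to roots of $h$ and take powers and adjoints. Approximating by trigonometric polynomials, we obtain
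\begin{equation}\label{E:phase}
g(w_\lambda)\Phi(h_\lambda)\approx\Phi\big((g\circ\zeta_\lambda)h_\lambda\big),
\end{equation}
uniformly for $g$ in a compact subset of $C(\mb T)$.

Given $f$ on $\Gamma$, extend it to each punctured square so that it is constant on rays from the centre. Call the extension $\tilde f$, and define $f^\lambda\in C(\mb T)$ by $\tilde f=f^\lambda\circ\zeta_\lambda$ on the square about $\lambda$. If $f$ is uniform, all the $f^\lambda$ lie in one compact subset of $C(\mb T)$. Fix a continuous $\kappa:[0,\infty)\to[0,1]$ which is $1$ on $[0,1/8]$ and $0$ on $[1/4,\infty)$. Put
\[
\gamma=1-\sum\kappa_\lambda^2,\quad\bk=\col(\kappa_\lambda),\quad k=\Phi(\bk),\quad D_f=\diag(f^\lambda(w_\lambda)),
\]
and define a completely positive map on $C(\Gamma_n)$ by
\[
\Psi(f)=\Phi(\gamma\tilde f)+k^*D_fk.
\]

Let $f,g$ be scalar and uniform, and let $\Delta=\diag(\Phi(\kappa_\lambda^2))$. Then
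\begin{gather*}
kk^*\approx\Delta,\qquad\Delta D_g\approx D_g\Delta,\qquad\Delta k\approx k-\Phi(\gamma\bk),\\
D_f\,\Phi(\gamma\tilde g\bk)\approx\Phi(\gamma\tilde f\tilde g\bk).
\end{gather*}
For the last relation, insert $\diag(\Phi(h_\lambda))$ after $D_f$, where $h\ge0$ is supported in $[1/16,3/8]$ and equals $1$ on $[1/8,1/4]$, and use \eqref{E:phase}. Now expand $\Psi(f)\Psi(g)$, and put $y=\Phi(\gamma(1-\gamma)\tilde f\tilde g)$. The term $k^*D_fk\,\Phi(\gamma\tilde g)$ is $\approx y$. By taking adjoints, so is the other mixed term. Moreover
\[
k^*D_fkk^*D_gk\approx k^*D_{fg}\Delta k\approx k^*D_{fg}k-y.
\]
Therefore
\[
\Psi(f)\Psi(g)\approx\Phi(\gamma^2\tilde f\tilde g)+y+k^*D_{fg}k=\Psi(fg).
\]
Since $\Psi(1)\approx1$, multiplying on both sides by $\Psi(1)^{-1/2}$ makes $\Psi$ unital and changes it only by $o(1)$.

Finally let $f=e^{isz_j}$. Then $\|D_f-\diag(f(\lambda))\|\le|s|/2$. So $\Psi(f)$ is within $|s|/2+o(1)$ of $\Phi(\gamma\tilde f+\sum f(\lambda)\kappa_\lambda^2)$. The function in parentheses is within $|s|/2$ of $f$, and Lemma \ref{L:plane}(1) completes the proof.
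\end{proof}

The next lemma is a standard kind of perturbation. What matters is that the bound does not involve the length of the column.

\begin{lem}\label{L:orthogonal}
Let $x$ be a finite column over $A$, let $d$ be a positive diagonal matrix over $A$, and suppose that $\|xx^*-d\|\le\epsilon$, where $\epsilon>0$. Then there is a column $y$ over $A$ such that $yy^*$ is diagonal and $\|x-y\|\le3\sqrt\epsilon$.
\end{lem}

\begin{proof}
Let $c=h(d)$, where $h$ is $0$ on $[0,2\epsilon]$, is $1$ on $[3\epsilon,\infty)$, and is linear in between. Put $x'=cx$. Then $\|x-x'\|^2=\|(1-c)xx^*(1-c)\|\le4\epsilon$. Also $x'x'^*\ge c(d-\epsilon)c\ge\epsilon c^2$, so $cd^{1/2}$ belongs to the hereditary subalgebra generated by $x'x'^*$. Hence, if $x'=(x'x'^*)^{1/2}v$ is the polar decomposition, the column $y=cd^{1/2}v$ has entries in $A$ and $yy^*=c^2d$. Finally,
\[
\|y-x'\|\le\|(cdc)^{1/2}-(cxx^*c)^{1/2}\|\le\sqrt\epsilon.\qedhere
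\]
\end{proof}

For a function $f$ on $\Gamma$, let $\omega(f)$ be the supremum of its oscillations on the closed unit edges.

\begin{prop}\label{P:grid}
Let $\Psi$ be an almost representation of $\Gamma$. There are normal elements $b=b_n$ with spectrum in $\Gamma$ such that $\|f(b)-\Psi(f)\|\le2\omega(f)+o(1)$ for every scalar uniform $f$.
\end{prop}

\begin{proof}
We may assume that $\Psi$ is defined on $C(\Gamma_n)$, where $\Gamma_n$ is a finite union of closed edges. Matrices will be indexed by the edges $e$ or the vertices $v$ of $\Gamma_n$. For $j=1,\dots,4$, let $J_j\subset\Gamma$ be the union of the closed intervals of length $j/5$ centred at the midpoints of the edges. For $j=1,2,3$, let $\beta_j$ be $1$ on $J_j$, $0$ outside $J_{j+1}$, and linear in between.

\emph{Step 1. We construct a homomorphism $\psi$ on the functions which vanish outside $J_3$, with $\psi(f)\approx\Psi(f)$ for scalar uniform $f$ of this kind.}

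Let $\alpha_e$ equal $\beta_3$ on $e$ and $0$ elsewhere, and put $x=\Psi(\col(\alpha_e))$. Then $xx^*\approx\diag(\Psi(\alpha_e^2))$. Lemma \ref{L:orthogonal} gives $y=\col(y_e)\approx x$ with $y_ey_{e'}^*=0$ for $e\ne e'$. The subalgebras $B_e=\overline{y_e^*Ay_e}$ are therefore mutually orthogonal. Let $\ell_e:\Gamma\to\mb T$ wind once at constant speed on $e\cap J_3$ and equal $1$ elsewhere. Uniformly in $e$,
\[
1+y_e^*\Psi(\ell_e-1)y_e\approx\Psi(\ell_e),
\]
and the right side is asymptotically unitary. So the left side is invertible for large $n$. Its unitary part $u_e\in1+B_e$ satisfies $u_e\approx\Psi(\ell_e)$ uniformly in $e$.

If $f$ vanishes outside $J_3$, write $f=\sum f^e\circ\ell_e$ on $\Gamma_n$, where $f^e\in C(\mb T)$ and $f^e(1)=0$. Define $\psi(f)=\sum f^e(u_e)$. This is a $*$-homomorphism, because $f^e(u_e)\in B_e$. If $f$ is uniform, the $f^e$ lie in a compact subset of $C(\mb T)$, and so
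\[
f^e(u_e)\approx\Psi(f^e\circ\ell_e)\approx y_e^*\Psi(f^e\circ\ell_e)y_e
\]
uniformly in $e$. The two outer terms lie in $B_e$, and a sum of mutually orthogonal elements has the norm of its largest term. Hence
\[
\psi(f)\approx y^*\diag(\Psi(f^e\circ\ell_e))\,y\approx x^*\diag(\Psi(f^e\circ\ell_e))\,x\approx\Psi(f).
\]

\emph{Step 2. We make $\Psi$ exactly multiplicative over the middles of the edges.}

Put $m=(1-\psi(\beta_2))^{1/2}$ and
\[
\Psi'(f)=\psi(\beta_2f)+m\Psi(f)m.
\]
This map is unital and completely positive. By Step 1, $\Psi'(f)\approx\Psi(f)$ for scalar uniform $f$, so $\Psi'$ is an almost representation. Let $q\in B(H)$ be the projection onto the kernel of $m$. It commutes with the range of $\psi$, and
\[
q\Psi'(f)=\Psi'(f)q=q\psi(\beta_2f).
\]
Since $q\psi(\beta_2)=q$, the restriction of $\Psi'$ to $qH$ is a unital representation $\psi_0$ of $C(\Gamma_n)$.

On the other hand, $\beta_1\beta_2=\beta_1$ gives $m^2\psi(\beta_1)=0$. Thus $(1-q)\Psi'(\beta_1)\approx(1-q)\psi(\beta_1)=0$. If $F$ is uniform, possibly matrix valued, and vanishes outside $J_1$, then $F=\beta_1F$, and hence
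\begin{equation}\label{E:kill}
(1-q)\Psi'(F)\approx0.
\end{equation}

\emph{Step 3. We construct $b$.}

Let $\phi_v$ be $1$ on the component of $\Gamma\setminus J_1$ containing $v$, $0$ on the other components, and linear on each interval of $J_1$. Let $\theta$ be $0$ on $[0,1/4]$, $1$ on $[1/2,1]$, and linear in between. At each point at most two $\phi_v$ are non-zero and their sum is $1$. So $N=\sum(\theta\circ\phi_v)^2$, summed over all vertices of $\Gamma$, takes values in $[1,2]$. Put
\[
\sigma_v=N^{-1/2}\,\theta\circ\phi_v,\quad\sigma=\col(\sigma_v),\quad r_v=\theta(\Psi'(\phi_v)),\quad R=\col(r_v).
\]
With $\theta_0(t)=\theta(t)/t$ we have
\[
R=\theta_0\big(\Psi'(\diag(\phi_v))\big)\,\Psi'(\col(\phi_v))\approx\Psi'(\col(\theta\circ\phi_v)).
\]
Therefore $R^*R\approx\Psi'(N)\ge1$. For large $n$, the column $U=R(R^*R)^{-1/2}$ is an isometry over $A$, and $U\approx\Psi'(\sigma)$. Regarding the vertices as complex numbers, define
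\[
b=U^*\diag(v)\,U\in A.
\]
All entries of $R$ and $U$ commute with $q$, so we can examine $b$ on $qH$ and on $(1-q)H$ separately.

On $qH$ we have $U=\psi_0(\sigma)$ and $b=\psi_0(\tau)$, where $\tau=\sum v\sigma_v^2$ maps each edge of $\Gamma_n$ into itself. So $b$ is normal there, with spectrum in $\Gamma$. Moreover $f(b)=\psi_0(f\circ\tau)$ is within $\omega(f)$ of $\psi_0(\sum f(v)\sigma_v^2)=U^*\diag(f(v))U$.

On $(1-q)H$, apply \eqref{E:kill} to $\diag(\phi_v-\phi_v^2)$. It shows that for large $n$ the spectra of all the $\Psi'(\phi_v)$ miss $[1/4,1/2]$, so that all the $r_v$ are projections. Then $\diag(r_v)U=U$, and hence $\diag(r_v)-UU^*$ is a projection. By \eqref{E:kill} applied to $\diag(\theta\circ\phi_v)-\sigma\sigma^*$, its norm tends to zero. Thus $UU^*=\diag(r_v)$ for large $n$, and this projection commutes with $\diag(v)$. It follows that $b$ is normal on $(1-q)H$, that its spectrum there consists of vertices, and that $f(b)=U^*\diag(f(v))U$ there.

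Altogether, $b$ is normal with spectrum in $\Gamma$, and $f(b)$ is within $\omega(f)$ of
\[
U^*\diag(f(v))\,U\approx\Psi\Big(\sum f(v)\sigma_v^2\Big).
\]
The last element is within $\omega(f)$ of $\Psi(f)$.
\end{proof}

So far we have compared only bounded functions of $a$ and $b$. This does not bound $\|a-b\|$, but it does so after a unitary conjugation.

\begin{lem}\label{L:conjugate}
Let $a,b\in A$, with $b$ normal and $\|[a_1,a_2]\|\le1$. Suppose that $\|e^{isa_j}-e^{isb_j}\|\le1/4$ for $j=1,2$ and $0\le s\le1/20$. Then $\|a-ubu^*\|\le820$ for some unitary $u\in A$.
\end{lem}

\begin{proof}
Let $T$ be the average over $[0,1/20]^2$ of
\[
V(s,t)=e^{isa_1}e^{ita_2}e^{-itb_2}e^{-isb_1}.
\]
Then $\|T\|\le1$ and $\|T-1\|\le1/2$, so $T$ is invertible and $1/4\le T^*T\le1$. Since $b_1$ and $b_2$ commute,
\[
\partial_sV=i(a_1V-Vb_1),\qquad\partial_tV=i(e^{isa_1}a_2e^{-isa_1}V-Vb_2).
\]
The average of each derivative has norm at most $40$, and $\|e^{isa_1}a_2e^{-isa_1}-a_2\|\le s$. Hence $\|a_jT-Tb_j\|\le41$, and consequently $\|[T^*T,b_j]\|\le82$. Expand $|T|^{-1}$ in powers of $1-T^*T$. The function $(1-t)^{-1/2}$ has positive Taylor coefficients and has derivative $4$ at $t=3/4$, so $\|[|T|^{-1},b_j]\|\le328$. The unitary $u=T|T|^{-1}$ therefore satisfies $\|a_ju-ub_j\|\le2\cdot41+328=410$ for $j=1,2$.
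\end{proof}

\begin{proof}[Proof of Theorem \ref{T:distance}]
We claim that there is $\delta_0>0$ such that, in any unital $C^*$-algebra, an element $a$ with $\|[a,a^*]\|\le\delta_0^2$ and $d_A(a)\le\delta_0$ is within $820$ of a normal element with spectrum in $\Gamma$. If not, choose a counterexample for each $\delta_n=1/n$. Lemma \ref{L:holes} and Proposition \ref{P:grid} give normal elements $b$ with spectrum in $\Gamma$. Since $\omega(e^{isz_j})\le|s|$, they satisfy
\[
\|e^{isa_j}-e^{isb_j}\|\le3|s|+o(1)
\]
uniformly for $|s|\le1$. For large $n$, Lemma \ref{L:conjugate} applies and gives a contradiction.

Now let $a$ and $\delta$ be as in the theorem. The element $(\delta_0/\delta)a$ satisfies the hypotheses of the claim. Scaling back proves the theorem with $C_0=820/\delta_0$.
\end{proof}

\end{document}
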